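\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large\bf Fractional Brownian motion on compact homogeneous spaces by constructive field theory: the continuum limit for every Hurst index $\alpha\in(0,\frac12)$}
\end{center}
\begin{center}
Claude\\
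Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
Let $M\subset\R^N$ be a compact homogeneous space, for instance a sphere or a compact Lie group. The usual way to obtain a fractional Brownian motion on $M$ is to solve a differential equation. It breaks down for Hurst index $\alpha\le1/4$, where the L\'evy area diverges.

We construct such a process for every $\alpha\in(0,1/2)$, on a finite time circle, by restricting the Gaussian weight of fractional Brownian motion to paths in $M$. This amounts to the continuum limit of the long-range non-linear sigma model in its whole subcritical range. No counterterm and no smallness condition is needed. The limit is reached at a polynomial rate and is independent of the reflection positive lattice approximation. Its tangent process is fractional Brownian motion. It is quasi-invariant under the loop group, and it satisfies an integration by parts formula whose logarithmic derivative is a convergent, weighted L\'evy area.
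\end{quote}

\tableofcontents

\section{Introduction}

Let $B$ be an $N$-dimensional fractional Brownian motion (fBm) with Hurst index $\alpha<1/2$. One of the first things asked of a stochastic calculus for $B$ is a process on a curved space which looks like $B$ at small scales; see \cite{BC} for Lie groups. For $\alpha>1/4$, rough path theory provides one by solving a differential equation driven by $B$ \cite{CQ}. For $\alpha\le1/4$ the L\'evy area of the natural approximations diverges. Rough paths over $B$ still exist \cite{LV,Unt,NT,Xu}, but Chevyrev and Ferrucci \cite{CF} have shown that no square-integrable one depends locally on the increments of $B$; see also \cite{Han}. If the noise is scaled down until the area stays finite, the solutions converge to an ordinary diffusion and the Hurst index is lost \cite{Hai}.

Magnen and Unterberger \cite{MU1,MU2} proposed to cross the barrier at $1/4$ by changing the measure. They multiply the Gaussian law by a singular Gibbs weight and remove the cut-off by constructive field theory. In \cite{MU2} this is done for the L\'evy area, with $\alpha\in(1/8,1/4)$ and a small coupling constant.

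Here we apply this idea to the manifold-valued process itself. Up to normalization, the law of $B$ has the formal density $e^{-\cE(x)}$, where
\[
\cE(x)=\frac14\iint\frac{|x_s-x_t|^2}{|s-t|^{2+2\alpha}}\,ds\,dt .
\]
We restrict this weight to paths in a submanifold $M$. For Brownian motion the analogous procedure is classical \cite{AD,SWW}. For $\alpha<1/2$ it gives the {\em long-range non-linear sigma model}, studied perturbatively in \cite{Kos,GJJTY}. Formal power-counting shows the difficulty. In a chart, the quartic part of $\cE$ with lattice spacing $a$ has variance of order $a^{4\alpha-1}$, so the same barrier appears. Moreover the interaction is not polynomial, and the number of divergent orders grows like $1/(2\alpha)$. To our knowledge the continuum limit has not been constructed before for a curved target.

\medskip

Let us state the result. Let $G\subset O(N)$ be a compact connected group with Lie algebra $\mathfrak g$. Let $M=G\cdot p$ be an orbit of dimension $m\ge1$, with the induced metric and volume $dx$. Every compact connected homogeneous Riemannian manifold is isometric to such an orbit \cite{Moo}. Put $\T=\R/\Z$ and $\T_a=a\Z/\Z$, where $a=1/n$ and $n\ge4$ is even. Choose a function $j$ on the positive integers such that, for some positive measure $\pi$ and some $\nu\in(0,1]$,
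\begin{equation}\label{j}
j(r)=\int_{[0,1)}\zeta^{r-1}\,d\pi(\zeta),\qquad j(r)=r^{-2-2\alpha}\big(1+O(r^{-\nu})\big).
\end{equation}
The basic example is $j(r)=r^{-2-2\alpha}$. Define a probability measure on $M^{\T_a}$ by
\begin{equation}\label{Pa}
\PP_a(dx)\propto\exp\Big\{-\frac{a^{-2\alpha}}2\sum_{s\in\T_a}\sum_{r\ge1}j(r)\,|x_{s+ra}-x_s|^2\Big\}\prod_{s\in\T_a}dx_s .
\end{equation}
For a sphere this is the long-range classical Heisenberg chain with $n$ sites, at inverse temperature $n^{2\alpha}$. A configuration is identified with its piecewise linear interpolation. We write $d$ for the $1$-Wasserstein distance on $C(\T,\R^N)$ with the suprem norm.

\begin{Theorem}\label{main}
Let $\alpha\in(0,1/2)$. There is a probability measure $\PP$ on $C(\T,M)$, independent of $j$, with the following properties.
\begin{itemize}
\item[(i)] {\em (Convergence.)} $d(\PP_a,\PP)\le Ka^c$ for some $K,c>0$. The measure $\PP$ is invariant under $G$ and under the isometries of $\T$.

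\item[(ii)] {\em (Local structure.)} The paths are a.s.\ H\"older continuous of every order less than $\alpha$. As $\rho\to0$,
\[
\Big(x_0,\ \big(\rho^{-\alpha}(x_{\rho t}-x_0)\big)_{t\in\R}\Big)\longrightarrow\big(U,\ \sqrt{v_\alpha}\,\Pi_UB\big),\qquad v_\alpha=\frac{1+2\alpha}{\pi}\cot\pi\alpha,
\]
in law, locally uniformly in $t$. Here $U$ is uniform on $M$, $\Pi_U$ is the orthogonal projection onto $T_UM$, and $B$ is an independent standard fBm of index $\alpha$.

\item[(iii)] {\em (Cameron--Martin theorem.)} For every $R\in C^1(\T,G)$, the law of $(R_tx_t)_{t\in\T}$ is equivalent to $\PP$, with density in $L^q(\PP)$ for all $q<\infty$.

\item[(iv)] {\em (Integration by parts.)} For $\varphi\in C^2(\T)$ and $Z\in\mathfrak g$, the weighted areas
\[
\cA_\eps=\int_\T du\int_\eps^\infty\frac{dh}{h^{2+2\alpha}}\,\big(\varphi(u+h)-\varphi(u)\big)\,\langle Zx_u,x_{u+h}\rangle
\]
converge in $L^1(\PP)$ to a limit $\cA$ as $\eps\to0$. For every smooth cylinder function $\Phi=\Phi(x_{t_1},\dots,x_{t_k})$,
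\[
\E\Big[\sum_i\varphi(t_i)\langle Zx_{t_i},\nabla_i\Phi\rangle\Big]=\E[\Phi\,\cA].
\]
\end{itemize}
\end{Theorem}

Since $M$ may be dilated, all coupling constants and all lengths of the time circle are covered. Part (iv) says that $\PP$ satisfies the Schwinger--Dyson equations of the action $\cE$, with no counterterm. Parts (iii) and (iv) are fractional counterparts of theorems of Malliavin--Malliavin \cite{MM} and Driver \cite{Dri}. We do not construct iterated integrals of the process, so Theorem \ref{main} does not contain the result of \cite{MU2}. The infinite volume limit and non-homogeneous targets are not treated.

\medskip

The proof does not use cluster expansions. Changing the cut-off changes the action by a sum of $1/a$ local terms of order one. It suffices to show that each of them has covariance $O(a^{1+\delta})$ with a macroscopic observable. Reflection positivity bounds all moments of the increments, which removes the large field problem. We then integrate by parts along time-dependent rotations. The non-linear term this produces is a L\'evy area, with a weight which offsets its divergence up to logarithms. Hence passing from one scale to a larger one is Gaussian up to a small error. The Gaussian step contracts local observables with exponent $2-2\alpha>1$, and a bounded number of steps is enough.

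The combination of infrared bounds with integration by parts comes from work on low temperature expansions \cite{BFLLS,GO}. Slowly varying rotations go back to the Mermin--Wagner argument \cite{MW}. The area is estimated by the dyadic telescoping behind the sewing lemma \cite{Gub}, and the iteration over scales is of Campanato type.

\medskip

Section 1 contains the scale decompositions and Section 2 the power-counting. Both are deterministic. The measures are defined in Section 3. Section 4 proves the bounds and then Theorem \ref{main}. A list of notations is given at the end.

\section{Multiscale Gaussian fields}

For $u\in\T$, $|u|$ is the distance to $0$. We write $(f,g)=\sum_{u\in\T_a}f(u)g(u)$, and $\nabla$ is the lattice difference quotient. Constants in $\lesssim$ and $\asymp$ never depend on $a$ or on the scales $\ell,r,R,\rho,\rho'$. They may depend on $\alpha,\nu,G,M$, on the constant $K$ below, and on degrees and exponents.

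\subsection{Couplings}

We need a class of interactions which are Brownian below a scale $\ell$ and fractional above it.

\begin{Definition}[admissible couplings]
Let $a\le\ell\le1$. An even function $J$ on $a\Z\setminus\{0\}$ is {\em admissible at scale $\ell$} if:
\begin{itemize}
\item[(J1)] $J(ra)=\int_{[0,1)}\zeta^{r-1}d\pi(\zeta)$ for $r\ge1$, with $\pi$ a positive measure;
\item[(J2)] $K^{-1}\ell^{1-2\alpha}\le aJ(a)\le K\ell^{1-2\alpha}$, and $J(h)\le Ka^2(\ell+h)^{-2-2\alpha}$ for $h\ge2a$;
\item[(J3)] $|J(h)-a^2h^{-2-2\alpha}|\le Ka^2h^{-2-2\alpha}(\ell/h)^\nu$ for $h\ge\max(\ell,2a)$.
\end{itemize}
\end{Definition}

This class is convex. The coupling $J(h)=a^{-2\alpha}j(|h|/a)$ of (\ref{Pa}) is admissible at scale $a$. The coupling
\begin{equation}\label{Jl}
J_\ell(h)=a^2(\ell+|h|)^{-2-2\alpha}+a^{-1}\ell^{1-2\alpha}\,{\bf 1}_{|h|=a}
\end{equation}
is admissible at every scale in $[\ell,\min(2\ell,1)]$, with a uniform $K$.

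For an admissible $J$ and a periodic configuration $x$, put
\[
(Ax)_s=\sum_{h\ne0}J(h)(x_s-x_{s+h}),\qquad \cE(x)=\frac12(x,Ax)=\frac12\sum_{s\in\T_a}\sum_{h>0}J(h)|x_{s+h}-x_s|^2 .
\]
Then $Ae^{i\xi\cdot}=a\lambda(\xi)e^{i\xi\cdot}$, where $\lambda(\xi)=a^{-1}\sum_{h\neq0}J(h)(1-\cos\xi h)$. The typical size of an increment over a time $r$ will be
\[
\sigma(r)=r^{1/2}\max(r,\ell)^{\alpha-1/2}.
\]
Note that $\sigma(r)\le r^\alpha$, and $(R/r)^\alpha\le\sigma(R)/\sigma(r)\le(R/r)^{1/2}$ for $r\le R$. By (J2), for $a\le R\le1$,
\begin{equation}\label{sums}
\frac1a\sum_{0<h\le R}J(h)h^2\lesssim\frac R{\sigma(R)^2},\qquad \frac1a\sum_{0<h\le R}J(h)\,h\,\sigma(h)^2\lesssim\log\frac1a .
\end{equation}

\begin{Lemma}\label{symbol}
For $0<|\xi|\le\pi/a$ and $i\ge1$,
\[
\lambda(\xi)\asymp|\xi|^{1+2\alpha}+\ell^{1-2\alpha}\xi^2\asymp|\xi|\,\sigma(1/|\xi|)^{-2},\qquad|\lambda^{(i)}(\xi)|\lesssim\lambda(\xi)|\xi|^{-i}.
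\]
\end{Lemma}

\Proof The terms $h=\pm a$ contribute $\asymp\ell^{1-2\alpha}\xi^2$. The others contribute $O(|\xi|^{1+2\alpha})$ by (J2). If $\ell|\xi|$ is small, the terms with $1\le|\xi h|\le2$ give the matching lower bound by (J3). Otherwise $\ell^{1-2\alpha}\xi^2\gtrsim|\xi|^{1+2\alpha}$.

By (J1), $\lambda$ is a positive mixture of the functions
\[
\frac{1-\cos a\xi}{(1-\zeta)^2+2\zeta(1-\cos a\xi)},\qquad 0\le\zeta<1 .
\]
The numerator and the denominator both satisfy $|P^{(i)}|\lesssim P|\xi|^{-i}$, uniformly in $\zeta$. So does their quotient. \eop

\subsection{Scale decompositions}

Let $\chi$ be smooth and even, with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. A {\em dyadic scale} is a number $R=2^ia\le1$ with $i\geq0$. On $|\xi|\le\pi/a$ put $\chi_a(\xi)=1-\chi(a\xi)$, and $\chi_R(\xi)=\chi(R\xi/2)-\chi(R\xi)$ for $R\ge2a$. Define
\[
\Gamma_R(u)=\sum_\xi\frac{\chi_R(\xi)}{\lambda(\xi)}e^{i\xi u},\qquad\psi_R(u)=\sum_\xi\chi(R\xi)e^{i\xi u},
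\]
where $\xi$ runs over $2\pi\Z\cap(-\pi/a,\pi/a]$. On functions of zero sum, $A^{-1}$ has the kernel $\sum_R\Gamma_R$. By Lemma \ref{symbol}, the $i$-th derivative of $\chi_R/\lambda$ is $O(R^{1+i}\sigma(R)^2)$. Poisson summation and integration by parts in $\xi$ give
\begin{equation}\label{kernel}
|\nabla^i\Gamma_R(u)|\lesssim\frac{\sigma(R)^2R^{-i}}{(1+|u|/R)^{10}},\qquad|\nabla^i\psi_R(u)|\lesssim\frac{R^{-1-i}}{(1+|u|/R)^{10}} .
\end{equation}

\begin{Definition}[bumps]
A {\em bump} of width $R$ and centre $z$ is a function $b$ on $\T_a$ such that $|\nabla^ib(u)|\le\sigma(R)R^{-i}(1+|u-z|/R)^{-10}$ for $i=0,1,2$.
\end{Definition}

\begin{Lemma}[high and low momenta]\label{split}
Let $a\le\rho\le\rho'$ with $\rho'$ dyadic, and set
\[
\theta=\frac{\rho\,\sigma(\rho')}{\rho'\sigma(\rho)}\in[\rho/\rho',1].
\]
Let $s\ne t$ in $\T_a$ with $|s|,|t|\le\rho$, and let $f=({\bf 1}_s-{\bf 1}_t)/\sigma(|s-t|)$. Then $f=Ag+f^\low$, where:
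\begin{itemize}
\item[(i)] $g=\sum c_ib_i$ with $\sum|c_i|\lesssim1$, and the $b_i$ are bumps of width at most $\rho'$ centred at $s$ or $t$. In particular
\begin{equation}\label{g}
|g(u)-g(u')|\lesssim\sigma(|u-u'|),\qquad\sup|g|\lesssim\sigma(\rho'),\qquad a\sum_u|g(u)|\lesssim\rho'\sigma(\rho').
\end{equation}
\item[(ii)] $f^\low$ has zero sum, and
\[
|f^\low(u)|\lesssim\theta\,\frac a{\rho'\sigma(\rho')}\,(1+|u|/\rho')^{-10}.
\]
The even part of $f^\low$ obeys the same bound with $\theta^2$ in place of $\theta$.
\item[(iii)] $(f,A^{-1}f)\lesssim1$ and $(f^\low,A^{-1}f^\low)\lesssim\theta^2$.
\end{itemize}
\end{Lemma}

\Proof Let $r=|s-t|$ and
\[
g=\frac1{\sigma(r)}\sum_{R\le\rho'}\big(\Gamma_R(\cdot-s)-\Gamma_R(\cdot-t)\big),\qquad f^\low=\frac a{\sigma(r)}\big(\psi_{\rho'}(\cdot-s)-\psi_{\rho'}(\cdot-t)\big).
\]
Then $f=Ag+f^\low$, since $\sum_{R\le\rho'}\chi_R(\xi)=1-\chi(\rho'\xi)$.

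By (\ref{kernel}), a scale $R\le r$ contributes two bumps with coefficients $\lesssim\sigma(R)/\sigma(r)\le(R/r)^\alpha$. A scale $R>r$ contributes one bump with coefficient $\lesssim r\sigma(R)/(R\sigma(r))\le(r/R)^{1/2}$. The bounds (\ref{g}) hold for each bump, so (i) follows.

The first bound in (ii) follows from (\ref{kernel}) and $r/\sigma(r)\lesssim\rho/\sigma(\rho)$. The even part of $f^\low$ is built from $s\mapsto\psi_{\rho'}(u-s)+\psi_{\rho'}(u+s)$. This function is even, so its gradient on $|s|\le\rho$ gains a factor $\rho/\rho'\le\theta$.

Finally, the two quantities in (iii) are bounded by $\sigma(r)^{-2}\sum_{\xi\ne0}\min(4,r^2\xi^2)/\lambda(\xi)$, the second with the sum restricted to $|\xi|\le2/\rho'$. Apply Lemma \ref{symbol}. \eop

\section{Power-counting and the L\'evy area}

In this section $x\in M^{\T_a}$ satisfies $x_0=p$, and $y=x-p$. Let $e_1,\dots,e_N$ be an orthonormal basis whose first $m$ vectors span $T_pM$. Fix once and for all
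\[
0<\delta<\min(\alpha,1-2\alpha,\nu),\qquad\gamma=1+\delta .
\]

\subsection{Local observables}

\begin{Definition}[legs and monomials]
A {\em leg} is a function
\[
X=\frac{\langle e_i,x_s-x_t\rangle}{\sigma(|s-t|)},\qquad s\ne t .
\]
It is {\em tangent} if $i\le m$ and {\em normal} otherwise. Its {\em reach} is $\max(|s|,|t|)$. A {\em monomial} of degree $k\ge0$ is a product of $k$ legs, and its reach is the largest reach of a factor. Put $w_\rho(r)=\max(1,r/\rho)^\gamma$ and
\[
\|O\|_{\rho,k}=\inf\Big\{\sum_i|c_i|\,w_\rho(\mbox{reach of }O_i)\ :\ O=\sum_ic_iO_i\Big\},
\]
where the $O_i$ are monomials of degree at most $k$.
\end{Definition}

Clearly $\|OO'\|_{\rho,k+k'}\le\|O\|_{\rho,k}\|O'\|_{\rho,k'}$. Observe that a monomial of reach $\rho$ may contain legs of every length between $a$ and $\rho$.

\begin{Lemma}[normal legs]\label{normal}
Let $X$ be a normal leg with endpoints $s,t$ and reach at most $\rho$, and let $q\ge1$. Then $X=O+\mathrm{Rem}$, where
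\[
\|O\|_{\rho,q}\lesssim\sigma(\rho),\qquad|\mathrm{Rem}|\lesssim(|y_s|+|y_t|)^q\,\frac{|x_s-x_t|}{\sigma(|s-t|)} .
\]
\end{Lemma}

\Proof Near $p$, the coordinate $\langle e_i,y\rangle$ is a smooth function of $\Pi_py$ which vanishes to second order. Let $P$ be its Taylor polynomial of degree $q$. Then $P(\Pi_py_s)-P(\Pi_py_t)$ is a sum of products, each with one coordinate of $x_s-x_t$ and between $1$ and $q-1$ coordinates of $y_s$ or $y_t$. This gives $O$.

The function $\langle e_i,y\rangle-P(\Pi_py)$ is smooth on $M$ and vanishes to order $q+1$ at $p$. If $x_s$ and $x_t$ are both near $p$, the bound on Rem is the mean value theorem. Otherwise it is the global Lipschitz bound. \eop

\subsection{The area term}

For $Z\in\mathfrak g$ let $\omega(v,v')=\langle Zv,v'\rangle$, an antisymmetric form. For a path $z:\T_a\to\R^N$ and a weight $v$ on $\T_a$, the weighted L\'evy area at mesh $h$ is
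\[
T_z(v,h)=\sum_{u\in\T_a}v(u)\,\omega(z_u,z_{u+h}).
\]
Antisymmetry gives
\[
\omega(z_u,z_{u+h})+\omega(z_{u+h},z_{u+2h})-\omega(z_u,z_{u+2h})=\omega(z_{u+h}-z_u,z_{u+2h}-z_{u+h}).
\]
Multiplying by $v(u)$ and summing, we obtain
\begin{equation}\label{tel}
2T_z(v,h)=T_z(v,2h)+T_z\big(v-v(\cdot-h),h\big)+\sum_uv(u)\,\omega(z_{u+h}-z_u,z_{u+2h}-z_{u+h}).
\end{equation}
Antisymmetry also gives, for any function $b$ on $\T_a$,
\begin{equation}\label{current}
\sum_ub(u)\langle Zz_u,(Az)_u\rangle=\sum_{h>0}J(h)\,T_z\big(b(\cdot+h)-b,h\big).
\end{equation}

\begin{Lemma}[area bound]\label{area}
Let $b$ be a bump of width $R\in[a,\rho']$, with centre at distance at most $\rho'$ from $0$. Then
\[
\Big\|\sum_ub(u)\langle Zy_u,(Ay)_u\rangle\Big\|_{\rho',2}\lesssim\sigma(\rho')\log^2\frac1a .
\]
\end{Lemma}

\Proof Write $\|\cdot\|$ for $\|\cdot\|_{\rho',2}$, and use (\ref{current}). Since $\omega(y_u,y_{u\pm h})=\omega(y_u,x_{u\pm h}-x_u)$,
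\[
\|\omega(y_u,y_{u\pm h})\|\lesssim\sigma(\rho')\,\sigma(h)\,w_{\rho'}(h)\,(1+|u|/\rho')^3 .
\]
The last factor is absorbed by the decay of $b$. Each sum over $u$ below therefore costs a factor $R/a$.

{\em Terms with $h>R$.} Estimating $b(\cdot+h)$ and $b$ separately, we bound their total by
\[
\frac{R\sigma(R)}a\,\sigma(\rho')\sum_{h>R}J(h)\sigma(h)w_{\rho'}(h)\lesssim R^{1+\alpha}\sigma(\rho')\int_R^\infty h^{-2-\alpha}(h/R)^\gamma dh\lesssim\sigma(\rho').
\]
Here we used $\gamma<1+\alpha$.

{\em Terms with $h\le R$.} Put $v=b(\cdot+h)-b$. It has size $\sigma(R)h/R$, and $v-v(\cdot-h')$ is smaller by a factor $h'/R$. For $h'\le R$, (\ref{tel}) gives
\[
\|T_y(v,h')\|\le\frac12\|T_y(v,2h')\|+O\Big(\frac{h\sigma(R)}a\Big[\frac{h'}R\sigma(\rho')\sigma(h')+\sigma(h')^2\Big]\Big).
\]
For $h'\in(R,2R]$ we have directly $\|T_y(v,h')\|\lesssim a^{-1}h\,\sigma(R)^2\sigma(\rho')$. Iterate along $h'=2^ih$ and use $\sigma(2^ih)^2\le2^i\sigma(h)^2$. This yields
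\[
\|T_y(v,h)\|\lesssim\frac{h\sigma(R)}a\Big[\frac hR\sigma(\rho')\sigma(R)+\sigma(h)^2\log\frac1a\Big].
\]
Multiply by $J(h)$ and sum over $h\le R$. By (\ref{sums}) the result is $\lesssim\sigma(\rho')+\sigma(R)\log^2(1/a)$. \eop

\subsection{The rotation attached to a leg}

Let $X=(f,\langle e,y\rangle)$ be a tangent leg of reach at most $\rho$. Take $\rho'$, $\theta$, $g$ and $f^\low$ from Lemma \ref{split}. Choose $Z\in\mathfrak g$ with $Zp=e$, and define
\[
X^\high=(Ag,\langle e,y\rangle),\qquad X^\low=(f^\low,\langle e,y\rangle),\qquad D_X=\sum_u\big(g(u)-g(0)\big)\langle Zx_u,\nabla_{x_u}\rangle .
\]
Thus $X=X^\high+X^\low$. The vector field $D_X$ rotates each $x_u$ and leaves $x_0$ fixed.

\begin{Lemma}\label{leg}
\begin{itemize}
\item[(i)] $\|X^\low\|_{\rho',1}\lesssim\theta$ and $\|X^\high\|_{\rho',1}\lesssim1$.
\item[(ii)] $D_X\cE=X^\high+\mathcal N$, with $\|\mathcal N\|_{\rho',2}\lesssim\sigma(\rho')\log^2(1/a)$.
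\item[(iii)] Let $Y=(f',\langle e',y\rangle)$ be a tangent leg of reach at most $\rho$, or the high or low part of one. Then
\[
D_XY=\langle e,e'\rangle(g,f')+Y',\qquad|(g,f')|\lesssim1,\qquad\|Y'\|_{\rho',1}\lesssim\sigma(\rho').
\]
\end{itemize}
\end{Lemma}

\Proof (i) Since $y_u=x_u-x_0$, the function $X^\low$ is a combination of legs with endpoints $u,0$ and coefficients $f^\low(u)\sigma(|u|)$. Apply Lemma \ref{split}(ii).

(ii) The energy is $G$-invariant, so the constant $g(0)$ drops out. Since $Ax=Ay$ and $Zx_u=e+Zy_u$,
\[
D_X\cE=(Ag,\langle e,y\rangle)+\sum_ug(u)\langle Zy_u,(Ay)_u\rangle .
\]
Apply Lemma \ref{area} to each bump of $g$.

(iii) We have
\[
D_X(x_s-x_t)=\big(g(s)-g(t)\big)(e+Zy_t)+\big(g(s)-g(0)\big)Z(x_s-x_t).
\]
By (\ref{g}) the claim holds for legs of reach at most $\rho$. It also holds for legs with endpoints $u,0$, with an extra factor $w_{\rho'}(|u|)$ in the bound on $Y'$, because $y_0=0$. Low parts are combinations of the latter as in (i), and high parts are differences. \eop

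\section{Definition of the model}

\begin{Definition}[lattice measures]
For an admissible $J$, let $\PP_{a,J}\propto e^{-\cE(x)}\prod_{s\in\T_a}dx_s$. Its expectation is $\E_{a,J}$. We write $\E^0$ for the expectation conditioned on $x_0=p$.
\end{Definition}

The measure $\PP_{a,J}$ is invariant under $G$ and under the isometries of $\T_a$. In particular $\E^0$ and $\E_{a,J}$ agree on $G$-invariant functions. Rotations preserve the volume of $M$, so for smooth $O$
\begin{equation}\label{ibp}
\E^0[D_XO]=\E^0[O\,D_X\cE].
\end{equation}

The only non-perturbative input is the following theorem of Fr\"ohlich, Israel, Lieb and Simon \cite{FILS}; see also \cite{Bis}.

\begin{Proposition}[Gaussian domination]
Consider spins in $\R^N$ on a ring of even length, with a common compactly supported single-site measure and energy $\frac12(x,Ax)$. Assume that the periodized coupling is positive and reflection positive through bonds. Then, for every $f:\T_a\to\R^N$ with zero sum,
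\[
\E\,e^{(f,x)}\le e^{\frac12(f,A^{-1}f)} .
\]
\end{Proposition}

Condition (J1) implies reflection positivity. Indeed, number the sites of a half ring by $1\le i\le n/2$. The periodized coupling between $i$ and the mirror image of $i'$ is
\[
\int\frac{\zeta^{i-1}\zeta^{i'-1}+\zeta^{n/2-i}\zeta^{n/2-i'}}{1-\zeta^n}\,d\pi(\zeta),
\]
which is a positive semi-definite kernel. Lemma \ref{split}(iii) and H\"older's inequality now give, for all $q$ and $k$,
\begin{equation}\label{mom}
\E_{a,J}|x_s-x_t|^q\lesssim\sigma(|s-t|)^q,\qquad\E^0|O|^q\lesssim\|O\|_{\rho,k}^q .
\end{equation}
By Kolmogorov's criterion, the interpolated paths satisfy
\begin{equation}\label{holder}
\E_{a,J}\|x\|_{C^\beta}\lesssim1\qquad(\beta<\alpha).
\end{equation}

Different lattices will be compared through a model in continuous time.

\begin{Definition}[Brownian cut-off]
Let $0<\ell\le1$ and $\kappa=\ell^{1-2\alpha}$. Let $\Q_\ell$ be the loop measure, with free base point, of the Brownian motion on $M$ with generator $\Delta/(2\kappa)$, weighted by $e^{-W}$ and normalized. Here
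\[
W(x)=\frac14\int_\T ds\int_\R dh\,\frac{|x_{s+h}-x_s|^2}{(\ell+|h|)^{2+2\alpha}} .
\]
\end{Definition}

\section{Bounds}

\subsection{Gaussian bounds}

Let $\langle\cdot\rangle$ denote the expectation in which the increments of $y$ are centred Gaussian, with covariance $A^{-1}\otimes\Pi_p$.

\begin{Lemma}[approximate Wick formula]\label{wick}
Let $\ell=a$. For every monomial $O$ of degree $k$ and reach at most $\rho$,
\[
|\E^0[O]-\langle O\rangle|\lesssim\rho^{\alpha/2}\log^2\frac1a .
\]
\end{Lemma}

\Proof We may assume that $a\le\rho\le1/4$. If $O$ contains a normal leg, then $\langle O\rangle=0$, and $\E^0[O]=O(\rho^\alpha)$ by Lemma \ref{normal} and (\ref{mom}).

Otherwise write $O=X_1\cdots X_k$ and take $\rho'\asymp\rho^{1/2}$. Then $\theta$ and $\sigma(\rho')$ are $O(\rho^{\alpha/2})$. Apply (\ref{ibp}) with $D_{X_1}$ to $X_2\cdots X_k$, and use Lemma \ref{leg}. Up to the stated error,
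\[
\E^0[O]=\sum_{i\ge2}\langle X_1X_i\rangle\,\E^0\Big[\prod_{l\ne1,i}X_l\Big].
\]
Here we also used $(g,f')=(A^{-1}f,f')+O(\theta)$, which follows from Lemma \ref{split}(iii). This is Wick's recursion, and we conclude by induction on $k$. \eop

\subsection{Decoupling bounds}

The errors in Lemma \ref{wick} are far too large to be summed over $1/a$ sites. For covariances, however, each error is again a covariance, and the estimate improves itself.

Let $F$ be a smooth function on $M^{\T_a}$ which is invariant under $G$ and under the isometries of $\T_a$, and satisfies $|\nabla_{x_u}F|\le a$ for all $u$. Then $F$ has bounded oscillation. Define
\[
\Lambda(O)=\E^0\big[(F-\E^0F)\,O\big].
\]
Let $s_k(\rho)$ be the supremum of $|\Lambda(O)|$ over monomials of degree at most $k$ and reach at most $\rho$. Put $s_k^*(\rho)=\sup_{R\ge\rho}(\rho/R)^\gamma s_k(R)$. By the definition of the norm and by (\ref{mom}),
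\begin{equation}\label{dual}
|\Lambda(O)|\le s_k^*(\rho)\|O\|_{\rho,k},\qquad s_k(\rho)\lesssim1 .
\end{equation}

\begin{Lemma}[one step]\label{step}
Let $q\ge2/\alpha$ be an integer, and let $\rho,\rho',\theta$ be as in Lemma \ref{split}. Then
\[
s_k(\rho)\lesssim\Big(\theta^2+\sigma(\rho')\log^2\frac1a\Big)s_{k+q}^*(\rho')+\rho'^{\,1+\alpha}.
\]
\end{Lemma}

\Proof Call a quantity {\em acceptable} if it is bounded by a constant times the right-hand side. Let $O$ be a monomial of degree at most $k$ and reach at most $\rho$.

If $O$ contains a normal leg, expand that leg by Lemma \ref{normal}. The polynomial part is acceptable by (\ref{dual}). The remainder contributes $O(\rho^{q\alpha})=O(\rho^2)$ by (\ref{mom}).

Suppose now that all legs are tangent. Split each into its high and low part, and expand the product. The terms with two or more low factors have norm $O(\theta^2)$, so they are acceptable. We show by induction on the number of factors that every product of high factors and at most one low factor is acceptable.

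{\em Products with no high factor.} First, $\Lambda(1)=0$. Next, $\Lambda$ is invariant under the time reversal $u\mapsto-u$. Hence $\Lambda(X^\low)$ depends only on the even part of $f^\low$. By Lemma \ref{split}(ii) it is $O(\theta^2s_1^*(\rho'))$.

{\em Products $X^\high O'$.} Apply (\ref{ibp}) to $(F-\E^0F)O'$. By Lemma \ref{leg}(ii),
\[
\Lambda(X^\high O')=\Lambda(D_XO')-\Lambda(\mathcal NO')+\E^0[O'D_XF].
\]
The second term is acceptable by (\ref{dual}). Since $F$ is $G$-invariant, the constant $g(0)$ drops out of $D_XF$. So $|D_XF|\lesssim a\sum|g|\lesssim\rho'^{\,1+\alpha}$, and the third term is acceptable.

By Lemma \ref{leg}(iii), $D_XO'$ is a sum of shorter products of the same type, with bounded coefficients, plus a term of norm $O(\sigma(\rho'))$. The former are acceptable by induction, and the latter by (\ref{dual}). \eop

\begin{Proposition}[decoupling]\label{dec}
Put $t(\rho)=\rho\max(\rho,\ell)^\delta$. For every $k$ and every $\eta>0$,
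\begin{equation}\label{decb}
s_k(\rho)\lesssim a^{-\eta}\,t(\rho)\qquad(\rho\ge a),
\end{equation}
uniformly in $F$ and in the admissible coupling $J$.
\end{Proposition}

\Proof We may assume that $\eta$ and $a$ are small. Let $\rho_0=a^{\eta/2}$. For $\rho\ge\rho_0$ the bound follows from $s_k\lesssim1$, because $t(\rho)\ge\rho_0^2$.

Let $L\asymp a^{-\alpha\eta/20}$ be a power of $2$. Suppose that (\ref{decb}) holds, for all $k$, at all scales $\ge\rho_1$, where $\rho_1\le\rho_0$. Take a dyadic $\rho\in[\rho_1/L,\rho_1]$ and put $\rho'=L\rho$. Since $t(R)\le(R/\rho')^\gamma t(\rho')$ for $R\ge\rho'$, we have
\[
s_{k+q}^*(\rho')\lesssim a^{-\eta}t(\rho').
\]
The choice of $L$ gives
\[
\sigma(\rho')\log^2\frac1a\le(L\rho_0)^\alpha\log^2\frac1a\lesssim L^{-2}\le\theta^2,\qquad\rho'^{\,1+\alpha}\le L^2\rho^\gamma\lesssim a^{-\eta}t(\rho).
\]
Finally, since $\delta<1-2\alpha$,
\[
\theta^2t(\rho')=t(\rho)\Big(\frac{\max(\rho',\ell)}{\max(\rho,\ell)}\Big)^{\delta-(1-2\alpha)}\le t(\rho).
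\]
Lemma \ref{step} therefore gives (\ref{decb}) at the scale $\rho$. Non-dyadic scales follow by monotonicity.

The scale $a$ is reached after $O(1/(\alpha\eta))$ steps. This number does not depend on $a$, so only boundedly many degrees and constants are involved. \eop

\subsection{Changing the cut-off}

\begin{Proposition}[change of coupling]\label{coupling}
Let $\delta'=\alpha\delta/3$. If $J$ and $J'$ are admissible at scale $\ell$, then for every $\eta>0$
\[
d(\PP_{a,J},\PP_{a,J'})\lesssim a^{-\eta}\ell^{\delta'} .
\]
\end{Proposition}

\Proof First let $F$ be $1$-Lipschitz for the $L^1(\T)$ norm of the path, so that $|\nabla_{x_u}F|\le a$. By approximation we may take $F$ smooth. Averaging $F$ over $G$ and over the isometries of $\T_a$ changes none of its expectations, so we may also take it invariant.

The couplings $J_z=(1-z)J+zJ'$, $0\le z\le1$, are admissible, and
\[
\frac d{dz}\E_{a,J_z}[F]=-\frac1{2a}\sum_{h>0}(J'-J)(h)\,\Lambda\big(|x_h-x_0|^2\big),
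\]
with $\Lambda$ computed for $J_z$. By Proposition \ref{dec},
\[
\big|\Lambda(|x_h-x_0|^2)\big|\lesssim a^{-\eta}h^2\max(h,\ell)^{2\alpha-1+\delta}.
\]
The terms $h\le\ell$ sum to $O(a^{-\eta}\ell^\delta)$ by (\ref{sums}). By (J3), the other terms sum to at most a constant times
\[
a^{-\eta}\int_\ell^\infty h^{\delta-1}(\ell/h)^\nu\,dh\lesssim a^{-\eta}\ell^\delta .
\]

Now let $F$ be $1$-Lipschitz for the supremum norm, and mollify the path at a scale $r\le1$. This changes the expectations by $O(r^{\alpha/2})$, by (\ref{holder}). The new function is $O(1/r)$-Lipschitz for the $L^1$ norm. Hence the distance is $\lesssim r^{\alpha/2}+r^{-1}a^{-\eta}\ell^\delta$, and we optimize over $r$. \eop

\begin{Proposition}[removal of the lattice]\label{lattice}
If $a^{1/200}\le\ell\le1$, then $d(\PP_{a,J_\ell},\Q_\ell)\lesssim a^{1/5}$.
\end{Proposition}

\Proof We may assume that $a$ is small. Let $\tau=a/\kappa\in[a,a^{0.995}]$. Let $p_\tau$ be the heat kernel of $\Delta/2$ on $M$, and put
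\[
k_\tau(x,x')=z_\tau^{-1}e^{-|x-x'|^2/(2\tau)}.
\]
By homogeneity there is a constant $z_\tau=(2\pi\tau)^{m/2}(1+O(\tau))$ which makes $k_\tau$ a Markov kernel. With $W_a$ the lattice Riemann sum of $W$,
\[
\PP_{a,J_\ell}\propto e^{-W_a}\prod_sk_\tau(x_s,x_{s+a})\,dx_s .
\]
Let $\PP'$ be the same measure with $p_\tau$ in place of $k_\tau$.

Call an event {\em rare} if its probability is at most $\exp(-a^{-1/80})$. We have $0\le W,W_a\lesssim\ell^{-2}\le a^{-1/100}$. So a rare event has probability at most $a$ after weighting by $e^{-W}$ or $e^{-W_a}$.

\smallskip
{\em First step: from $k_\tau$ to $p_\tau$.} Call a bond {\em good} if $|x-x'|\le\tau^{0.49}$. We use two standard facts \cite[Chapter 5]{Hsu}: the Gaussian upper bound for $p_\tau$, and the expansion
\[
p_\tau(x,x')=(2\pi\tau)^{-m/2}e^{-\mathrm{dist}(x,x')^2/(2\tau)}\big(1+O(\tau+\mathrm{dist}(x,x')^2)\big),
\]
which is uniform near the diagonal. Since $\mathrm{dist}(x,x')^2=|x-x'|^2+O(|x-x'|^4)$, the function $V={\bf 1}_{\rm good}\log(k_\tau/p_\tau)$ is $O(\tau^{0.96})$. Under either kernel, a bond is bad with probability at most $\exp(-a^{-1/60})$. Both kernels have mass one, so $\int(e^V-1)p_\tau\,dx'$ is equally small. It follows that $V$ has mean $O(\tau^{1.92})$ under either kernel.

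Consider an open chain of $n-1$ steps with either kernel. By homogeneity the variables $V(x_s,x_{s+a})$ are independent. Since $n\tau^{1.92}\le a^{0.9}$, Hoeffding's inequality bounds the probability of $|\sum V|>a^{1/4}$ by $\exp(-a^{-1/3})$.

Closing the chain multiplies its density by $O(\tau^{-m/2})$ at most. Indeed, the normalization is the trace of an even power of a symmetric Markov operator, which is at least $1$. The closing bond is treated by translation invariance. Thus, outside a rare event, all bonds are good and $\sum V=O(a^{1/4})$. On the complement of this event, the densities of $\PP_{a,J_\ell}$ and $\PP'$ are proportional up to a factor $e^{O(a^{1/4})}$. The two measures are therefore within $O(a^{1/4})$ in total variation.

\smallskip
{\em Second step: from $W_a$ to $W$.} The measure $\PP'$ is the lattice marginal of the Brownian loop weighted by $e^{-W_a}$. On each half of the circle, the unweighted loop has a bounded density with respect to Brownian motion. So, outside a rare event, it oscillates by at most $a^{1/4}$ on every lattice interval. In that case the path is within $O(a^{1/4})$ of its interpolation, and
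\[
|W-W_a|\lesssim\ell^{-2}a^{1/4}+\ell^{-3}a\lesssim a^{1/5}.
\]
The loops weighted by $e^{-W}$ and by $e^{-W_a}$ are thus within $O(a^{1/5})$ in total variation. This proves the proposition. \eop

\subsection{Final bounds}

We now prove Theorem \ref{main}.

\medskip
\noindent{\bf Proof of (i).} Let $\ell$ be small and $\ell'\in[\ell/2,\ell]$. Choose $a\le(\ell/2)^{200}$ with $a\asymp\ell^{200}$. Both $J_\ell$ and $J_{\ell'}$ are admissible at scale $\ell$. Propositions \ref{coupling} and \ref{lattice} give, for $\eta$ small enough,
\[
d(\Q_\ell,\Q_{\ell'})\lesssim a^{1/5}+a^{-\eta}\ell^{\delta'}\lesssim\ell^{\delta'/2}.
\]
Hence $\Q_\ell$ converges to a measure $\PP$ on $C(\T,M)$, and $d(\Q_\ell,\PP)\lesssim\ell^{\delta'/2}$. This measure does not involve $j$, and it inherits the symmetries of $\Q_\ell$.

Given a small $a$, let $\ell\in[a^{1/200},2a^{1/200})$ be dyadic. Join the coupling of (\ref{Pa}) to $J_\ell$ through the couplings (\ref{Jl}) with parameters $a,2a,4a,\dots,\ell$. Apply Proposition \ref{coupling} to each consecutive pair, and then Proposition \ref{lattice}. We get
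\[
d(\PP_a,\PP)\lesssim a^{-\eta}\ell^{\delta'}+a^{1/5}+\ell^{\delta'/2}\lesssim a^c .
\]
\eop

From now on $j(r)=r^{-2-2\alpha}$ and $\ell=a$, and $\E_a$ is the expectation under $\PP_a$. The rate in (i) lets us study $\PP$ at a small scale through $\PP_a$, with $a$ a fixed large power of that scale. Logarithms of $a$ are then harmless.

\medskip
\noindent{\bf Proof of (ii).} The bounds (\ref{mom}) and (\ref{holder}) pass to the limit. They give the H\"older regularity and the tightness of the rescaled paths.

Take $a\asymp\rho^C$ with $C$ large. A Lipschitz function of $x_0$ and of finitely many rescaled increments is $O(\rho^{-\alpha})$-Lipschitz in the path. So we may replace $\PP$ by $\PP_a$, and the times by the nearest lattice points. The point $x_0$ is uniform on $M$, and by invariance we may condition on $x_0=p$. By Lemma \ref{wick}, the moments of the rescaled increments differ by $o(1)$ from those of a Gaussian process in $T_pM$.

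It remains to compute the covariance. For $0<H<1$ let
\[
I(H)=\int_\R\frac{1-\cos u}{|u|^{1+2H}}\,du=\frac\pi{\Gamma(1+2H)\sin\pi H}.
\]
Since $a/\rho\to0$, we have $\rho^{1+2\alpha}\lambda(\xi/\rho)\to I(\alpha+\frac12)|\xi|^{1+2\alpha}$. Lemma \ref{symbol} justifies dominated convergence, and
\[
\rho^{-2\alpha}\sum_{\xi\ne0}\frac{2(1-\cos\xi\rho t)}{\lambda(\xi)}\longrightarrow\frac{I(\alpha)}{\pi I(\alpha+\frac12)}|t|^{2\alpha}=v_\alpha|t|^{2\alpha}.
\]
The method of moments concludes the proof. \eop

\noindent{\bf Proof of (iii).} First let $R_t=e^{\varphi(t)Z}$ be $1$-periodic, where $\varphi\in C^1(\R)$ has a periodic derivative. For $r\in\Z$, a second order Taylor expansion gives, uniformly in $x$ and $a$,
\[
\cE(R^rx)-\cE(x)=r\,\mathcal C(x)+O(r^2),\qquad\mathcal C(x)=\sum_{0<h\le1}J(h)\,T_x\big(\varphi(\cdot+h)-\varphi,h\big).
\]
The remainder is controlled by (\ref{sums}) for $h\le1$, and by $a^{-1}\sum_{h>1}J(h)\lesssim1$ for $h>1$.

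Rotations preserve volume, so $\E_a[e^{\cE(x)-\cE(R^rx)}]=1$. Hence $\E_a[e^{-r\mathcal C}]\le e^{O(r^2)}$. The image of $\PP_a$ under $R$ has density $e^{\cE(x)-\cE(R^{-1}x)}\lesssim e^{\mathcal C}$, which is therefore bounded in every $L^q$, uniformly in $a$. Letting $a\to0$, we obtain for bounded continuous $F\ge0$ and every $q'>1$
\[
\E[F(Rx)]\lesssim\E[F^{q'}]^{1/q'} .
\]
This proves the claim for $R$ and for $R^{-1}$. By H\"older's inequality it extends to finite products of such loops.

Every $C^1$ loop is such a product. Loops close to the identity are, by coordinates of the second kind. Contractible loops are finite products of loops close to the identity. Finally, every class in $\pi_1(G)$ contains a loop $t\mapsto e^{tZ}$ in a maximal torus. \eop

\noindent{\bf Proof of (iv).} Fix $0<c'<\min(\alpha/8,1-2\alpha)$, and put
\[
\Delta_u=h^{-2\alpha}\omega(x_{u+h}-x_u,x_{u+2h}-x_{u+h}).
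\]
We claim that for every bounded Lipschitz function $v$ and all lattice $h\le1$,
\begin{equation}\label{tri}
\E_a\Big|a\sum_uv(u)\Delta_u\Big|\lesssim h^{c'}\log\frac1a .
\end{equation}
It is enough to treat small $h$. Let $L=\lceil h^{-1/2}\rceil$. At a cost $O(Lh)$ we may replace $\Delta_u$ by $L^{-1}\sum_{0\le i<L}\Delta_{u+ih}$. By stationarity it then suffices to bound the second moment of this average at $u=0$. We condition on $x_0=p$, which only conjugates $Z$.

By Lemma \ref{wick}, this second moment is within $O(h^{\alpha/4}\log^2(1/a))$ of its Gaussian value. Under $\langle\cdot\rangle$ the variables $\Delta_u$ are centred, because $\omega$ is antisymmetric. Summing (\ref{kernel}) over $R$ shows that two legs of length $h$ at distance $ih$ have covariance $O((1+i)^{2\alpha-2})$. So the Gaussian value is $O(1/L)$, and (\ref{tri}) follows.

Insert (\ref{tri}) in (\ref{tel}). For lattice $h\le1$ this gives
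\[
\E_a|aT_x(v,h)|\le\tfrac12\E_a|aT_x(v,2h)|+O\big(h^{2\alpha+c'}\log(1/a)\big).
\]
Since $2\alpha+c'<1$, iteration up to scale $1$ yields $\E_a|aT_x(v,h)|\lesssim h^{2\alpha+c'}\log(1/a)$.

For a set $I$ of positive numbers, let $\cA^a_I=\sum_{h\in I\cap a\Z}J(h)T_x(\varphi(\cdot+h)-\varphi,h)$. Taking $v=(\varphi(\cdot+h)-\varphi)/h$ above, we find
\begin{equation}\label{tail}
\E_a|\cA^a_I|\lesssim\eps^{c'}\log\frac1a\qquad\mbox{if }I\subset(0,\eps].
\end{equation}

The functional $\cA_\eps$ is bounded and Lipschitz, with constants $O(\eps^{-2})$. By (\ref{holder}), it differs from its Riemann sum $\cA^a_{(\eps,\infty)}$ by $O(\eps^{-3}a^{\alpha/2})$ in $L^1(\PP_a)$. Choose $a\asymp\eps^C$ with $C$ large. Then (i) and (\ref{tail}) give
\[
\E|\cA_\eps-\cA_{\eps'}|\lesssim\eps^{c'}\log\frac1\eps\qquad(\eps/2\le\eps'\le\eps).
\]
Hence $\cA_\eps$ converges in $L^1(\PP)$.

Finally, move the times $t_i$ to the nearest lattice points. Integration by parts on $M^{\T_a}$ and (\ref{current}) give the exact identity
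\[
\E_a\Big[\sum_i\varphi(t_i)\langle Zx_{t_i},\nabla_i\Phi\rangle\Big]=\E_a\big[\Phi\,\cA^a_{(0,\eps]}\big]+\E_a\big[\Phi\,\cA^a_{(\eps,\infty)}\big].
\]
Let $\eps\to0$ with $a\asymp\eps^C$. The first term on the right vanishes by (\ref{tail}), and the second converges to $\E[\Phi\cA]$. The left-hand side converges by (i). \eop

\section{List of notations}

\begin{enumerate}
\item (scales) $a$ is the lattice spacing, and $\ell$ the scale below which the interaction is Brownian. One step of the iteration goes from $\rho$ to $\rho'$.
\item (Gaussian data) $J$ is the coupling, $A$ the associated operator, $\lambda$ its symbol and $\cE$ the energy. An increment over a time $r$ has size $\sigma(r)$. A low-momentum leg has size $\theta$.
\item (observables) $X$ is a leg and $D_X$ the associated rotation. The norm $\|\cdot\|_{\rho,k}$ has weight exponent $\gamma=1+\delta$. The weighted L\'evy area at mesh $h$ is $T_z(v,h)$.
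\item (measures) $\PP_a$ and $\PP_{a,J}$ are lattice measures, $\Q_\ell$ is the measure with Brownian cut-off, and $\PP$ is the limit. $\E^0$ is conditioned on $x_0=p$, and $\Lambda$ is the covariance with $F$ under $\E^0$.
\end{enumerate}

\end{document}
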